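\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{teoD}{Theorem D}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\nil}{\mathsf{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title{Extensive chaos in lattices with local noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider conservative dynamics on a large periodic lattice, driven by independent local noise. We prove that the number of Lyapunov exponents above a fixed positive threshold is proportional to the volume, unless certain local derivatives preserve a measure on flags. For coupled standard maps this gives extensive chaos for every non-trivial finite-range potential and arbitrarily weak additive noise. We also treat two dissipative systems: weakly damped standard maps, and the Lorenz 96 model with additive and multiplicative noise.
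\end{abstract}

\maketitle

\section{Introduction}

For a system made of many interacting sites, the sign of the top Lyapunov exponent carries little information. The entropy and the number of unstable degrees of freedom depend on the whole spectrum, and one wants to know how they grow with the size of the system.

Chaos is called \emph{extensive} when they grow in proportion to the volume. This picture was proposed by Ruelle \cite{R} and is supported by many numerical studies, for instance those of Livi, Politi and Ruffo \cite{LPR} on oscillator chains and of Karimi and Paul \cite{KP} on the Lorenz 96 model. Upper bounds of the expected order hold in great generality (Ruelle \cite{R}, Collet and Eckmann \cite{CE}). Here we study the problem of finding matching lower bounds.

Such bounds are known when hyperbolicity is built into the model, as for hard spheres (Sinai and Chernov \cite{SC}) and weakly coupled expanding maps (Bunimovich and Sinai \cite{BS}), and for isotropic random matrices, whose spectrum can be computed (Newman \cite{N}). Without such a structure, even one deterministic site is hard: positive entropy for the standard map at large parameters has only just been obtained \cite{O,Sl}.

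In the presence of noise there is a general tool, the Invariance Principle, which goes back to Furstenberg \cite{F} and was developed by Virtser \cite{V}, Ledrappier \cite{L}, Baxendale \cite{Ba} and Avila and Viana \cite{AV}. It says that the top exponent is positive unless the derivative preserves a family of projective measures. Its quantitative forms, including the non-stationary ones of Goldsheid \cite{G} and Gorodetski and Kleptsyn \cite{GK}, bound from below the top exponent \emph{multiplied by the dimension}. They do not say how many exponents stay away from zero. Our first result is a version of the principle that does. (The terms are defined in the next section.)

\begin{teoA}
A conservative random circuit is extensively chaotic, unless its switches preserve flag measures.
\end{teoA}

The second alternative is a condition on finitely many sites at a time, and it can be excluded by hand. We do so for coupled standard maps, a basic model of Hamiltonian chaos with many degrees of freedom (Kaneko and Konishi \cite{KK}). Blumenthal, Xue and Yang \cite{BXY} estimated the exponents of their random perturbations for a fixed number of sites and strong kicks. Our second result is uniform in the number of sites and puts no condition on the strength of the kicks, the coupling or the noise.

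\begin{teoB}
A lattice of standard maps with a non-trivial finite-range potential and non-arithmetic additive noise is extensively chaotic.
\end{teoB}

The method also tolerates dissipation. For the Lorenz 96 model on a fixed number of sites, one positive exponent was obtained by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP} with additive noise and small damping, and by Agazzi, Mattingly and Melikechi \cite{AMM} for a conservative random splitting. In Theorem D, with multiplicative as well as additive noise, we obtain a positive fraction of positive exponents, for a range of damping that does not shrink as the system grows. Theorem C does the same for damped standard maps with additive noise only.

\section{Preliminaries and Statements}

Fix $d\geq 1$. Let $\Lambda=(\Z/N\Z)^d$ and $Q_r=\{-r,\dots,r\}^d$. We regard $Q_r$ as a subset of $\Lambda$ when $N$ is large.

Let $M$ be a Riemannian manifold with a Borel probability measure $\mu$. For a finite set $Q$, denote by $\Diff_\mu(M^Q)$ the group of $C^1$ diffeomorphisms of $M^Q$ that preserve both the product measure $\mu^Q$ and the Riemannian volume, with the compact-open $C^1$ topology. A map of $M^\Lambda$ is \emph{supported in} $Q$ if it is the product of a map of $M^Q$ and the identity of $M^{\Lambda\setminus Q}$.

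\begin{defn}[Random circuit]\label{circuit}
A \emph{conservative random circuit} of range $R\geq1$ and depth $D$ is given by Borel probability measures $\nu_1,\dots,\nu_D$ on $\Diff_\mu(M^{Q_R})$ such that, for each $j$,
\begin{enumerate}[label=(\alph*)]
\item any two elements of $\supp\nu_j$, translated to distinct sites, commute;
\item $\iint (\log\|Dg_z\|)^2\,d\mu^{Q_R}(z)\,d\nu_j(g)<\infty$.
\end{enumerate}
\end{defn}

Put $\nu_{j+D}=\nu_j$. For $j\geq1$ and $x\in\Lambda$, the \emph{gate} $g_{j,x}$ is a sample of $\nu_j$ translated to the site $x$. All gates are independent. The $j$-th \emph{layer} is $L_j=\prod_{x}g_{j,x}$, and the dynamics up to time $t$ is $F^t=L_{tD}\circ\cdots\circ L_1$. Some of the $\nu_j$ may be Dirac masses, so the definition includes deterministic lattices perturbed by noise.

By the Theorem of Oseledets there are $n=|\Lambda|\dim M$ Lyapunov exponents $\lambda_1(z)\geq\cdots\geq\lambda_n(z)$ at $\mu^\Lambda$-almost every point, and they do not depend on the realization of the gates. We write
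$$\Sigma^+_N=\int\sum_i\max(\lambda_i,0)\,d\mu^\Lambda .$$
Under the usual compactness and $C^2$ hypotheses, this is the entropy of the random system \cite{LY}.

\begin{defn}[Extensive chaos]
The circuit is \emph{extensively chaotic} if there is $c>0$ such that, for every large $N$,
$$\int\#\{i:\lambda_i(z)\geq c\}\,d\mu^\Lambda(z)\geq c\,|\Lambda|.$$
In particular, $\Sigma_N^+\geq c^2|\Lambda|$.
\end{defn}

\begin{obs}\label{cone}
Let $w$ be supported in $Q_r$ and let $L$ be a product of gates from one layer. Gates with sites outside $Q_{r+R}$ commute with $w$ and with the other gates of $L$. They can therefore be deleted from $L^{-1}wL$ and $LwL^{-1}$, and both maps are supported in $Q_{r+2R}$.
\end{obs}

\begin{defn}[Switch]
Choose the gates of the first $j-1$ layers in the supports of their laws, and let $P=L_{j-1}\circ\cdots\circ L_1$. If $g$ and $g'$ belong to the support of the law of $g_{j,x}$, we call $P^{-1}g^{-1}g'P$ a \emph{switch} at $(j,x)$. We denote by $\Gamma_k$ the set of all switches with $j\leq k$ and $x\in Q_k$.
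\end{defn}

A switch records the effect of changing a single gate. Let $r_k=k(2R+1)$. By Remark \ref{cone}, the elements of $\Gamma_k$ are supported in $Q_{r_k}$ and involve only gates with sites in $Q_{r_k}$. In particular, they do not depend on $N$ when $N$ is large.

\begin{defn}[Flag measure]
Let $\mathcal{E}$ be a vector bundle over a probability space $(\X,m)$. A \emph{flag measure} is a probability measure on the bundle of complete flags of $\mathcal{E}$ that projects to $m$. A family of diffeomorphisms \emph{preserves a flag measure over} $Q$ if some flag measure of $TM^Q\to(M^Q,\mu^Q)$ is invariant under all their derivatives.
\end{defn}

\begin{obs}\label{restrict}
If a family supported in $Q$ preserves a flag measure over some $Q'\supset Q$, then it preserves one over $Q$. To see this, intersect each flag with the summand $TM^Q$ and discard repetitions. This operation is measurable and equivariant.
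\end{obs}

We can now state the first two theorems precisely.

\begin{teoA}
For every conservative random circuit, at least one of the following holds:
\begin{enumerate}[label=\emph{(\alph*)}]
\item the circuit is extensively chaotic;
\item for every $k\geq1$, the family $\Gamma_k$ preserves a flag measure over $Q_{r_k}$.
\end{enumerate}
\end{teoA}

The noise may be discrete, the dynamics may have conserved quantities, and ergodicity is not assumed.

Let $\T=\R/\Z$. A \emph{finite-range potential} is a function $V(q)=\sum_{x\in\Lambda}\Phi(q|_{x+Q_R})$ on $\T^\Lambda$, where $\Phi\colon\T^{Q_R}\to\R$ is a fixed $C^2$ function. It is \emph{non-trivial} if it is not constant for large $N$. A probability measure on $\T$ is \emph{non-arithmetic} if it is not carried by a coset of a finite subgroup. For example, two atoms at an irrational distance are enough, however small that distance is.

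\begin{teoB}
Let $V$ be a non-trivial finite-range potential, and let $\xi_t(x)$, for $t\geq0$ and $x\in\Lambda$, be independent with a common non-arithmetic law. Consider on $(\T^2)^\Lambda$ the dynamics
\begin{equation}\label{standard}
p_{t+1}=p_t-\nabla V(q_t)+\xi_t,\qquad q_{t+1}=q_t+p_{t+1}.
\end{equation}
The Lebesgue measure is ergodic, and there is $c>0$ such that, for every large $N$, at least $c|\Lambda|$ of its Lyapunov exponents are larger than $c$.
\end{teoB}

\subsection{Dissipative case}

Now let the momenta be real, let $\xi_t(x)$ be independent standard Gaussian variables, and consider
\begin{equation}\label{damped}
p_{t+1}=(1-\gamma)p_t-\nabla V(q_t)+\sigma\xi_t,\qquad q_{t+1}=q_t+p_{t+1},
\end{equation}
with $0<\gamma<1$ and $\sigma>0$. The second moment of $p_t$ stays bounded and the two-step transition density is positive. So there is a unique stationary measure, and the exponents are constant.

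\begin{teoC}
For every non-trivial finite-range potential $V$ and every $\sigma>0$ there is $c\in(0,1)$ such that, for every $0<\gamma\leq c$ and every large $N$, at least $c|\Lambda|$ Lyapunov exponents of \eqref{damped} are larger than $c$.
\end{teoC}

Our last result is in continuous time. On $\R^{\Z/N\Z}$ consider the vector fields
$$X_k=u_{k-1}\left(u_{k+1}\partial_k-u_k\partial_{k+1}\right).$$
The $k$-th component of their sum is $(u_{k+1}-u_{k-2})u_{k-1}$, the Lorenz 96 nonlinearity. This is the decomposition used in \cite{AMM}. We study the Stratonovich equation
\begin{equation}\label{lorenz}
du=\Big(\sum_kX_k(u)-\epsilon u\Big)dt+\sqrt{2\epsilon}\,dW+\sigma\sum_kX_k(u)\circ dW'_k,
\end{equation}
where $W$ and $W'$ are independent Brownian motions in $\R^N$. Each $X_k$ is divergence free and tangent to the spheres. Hence solutions do not explode and the standard Gaussian measure is stationary. It is ergodic when $\epsilon>0$, by ellipticity.

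\begin{teoD}
There is an absolute constant $a>0$ with the following property. For every $\sigma>0$ there is $c>0$ such that, for every $N\geq4$ and every $0<\epsilon\leq a\sigma^2$, at least $cN$ Lyapunov exponents of \eqref{lorenz} are larger than $a\sigma^2$. Moreover, the sum of the positive exponents is at least $a\sigma^2N$.
\end{teoD}

Our constants come from compactness and are not explicit. We prove nothing about noiseless lattices, nor about convergence of the distribution of the exponents as $N\to\infty$. In continuous time the proof needs multiplicative noise, and we leave the following case open.

\begin{conj}
For $\sigma=0$ and every small $\epsilon>0$ there is $c>0$ such that \eqref{lorenz} has at least $cN$ Lyapunov exponents larger than $c$, for every large $N$.
\end{conj}

\subsection{Strategy of the proof}

To a random cocycle $G$ we attach a number $\kappa(G)\geq0$, which measures how far $G$ is from sending some density on the fibers to a non-random density. This number does not decrease when we add coordinates on which $G$ acts trivially.

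In Section 4 we prove that $\kappa$ adds up along a composition of independent cocycles, and that the total is bounded by the growth of \emph{volumes}, with a factor that does not depend on the dimension. The idea is to choose a Gaussian tangent vector that is of bounded size at both the initial and the final time. Such a vector depends on the noise. However, the information it carries about the noise, at either end, is bounded in terms of the sum of the positive exponents. We also prove that $\kappa(G)=0$ forces an invariant flag measure.

In the applications we find a number of independent local factors proportional to the space-time volume, each with $\kappa$ bounded below on average. In Section 5 they are obtained by freezing the gates outside sparse boxes, in Section 6 by freezing most of the trajectory, and in Section 7 by a splitting scheme. Invariant flag measures are always excluded in the same way, by exhibiting two shears with no common invariant flag.

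\section{Random Cocycles}

Let $(\X,m)$ be a standard probability space and $\mathcal{E}\to\X$ a measurable Euclidean vector bundle of rank $n$. We give $\mathcal{E}$ the measure $dm(x)\,dv$, where $dv$ is the Lebesgue measure on the fiber, and we write $\|\cdot\|_2$ for the norm of $L^2(\mathcal{E})$.

A \emph{cocycle} is a bimeasurable bijection $G(x,v)=(g(x),A(x)v)$ of $\mathcal{E}$ such that $g$ preserves $m$ and each $A(x)\colon\mathcal{E}_x\to\mathcal{E}_{g(x)}$ is linear with $|\det A(x)|=1$. It preserves the measure on $\mathcal{E}$. A \emph{random cocycle} depends, jointly measurably, on a random parameter $\omega$. When $\X$ is a point, it is just a random matrix.

\begin{defn}
Let $\mathcal{D}$ be the set of non-negative $\varphi\in L^2(\mathcal{E})$ such that $\int\varphi(x,v)^2\,dv=1$ for almost every $x$. For a random cocycle $G$, define
$$\kappa(G)=\inf_{\varphi,\psi\in\mathcal{D}}\E\,\|\varphi-\psi\circ G\|_2^2 .$$
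\end{defn}

Since $\mathcal{D}$ is separable, the infimum can be taken over a countable set. Thus $\kappa$ depends measurably on any additional parameters.

\begin{lemma}\label{local}
If $\mathrm{Id}$ is the identity of another such bundle $\mathcal{E}'\to\X'$, then $\kappa(G\times \mathrm{Id})\geq\kappa(G)$.
\end{lemma}

\begin{proof}
Given $\varphi$ and $\psi$ in the set $\mathcal{D}$ of $\mathcal{E}\times\mathcal{E}'$, let $\bar\varphi(z)=\|\varphi(z,\cdot)\|_{L^2(\mathcal{E}')}$ for $z\in\mathcal{E}$, and define $\bar\psi$ likewise. These functions belong to the set $\mathcal{D}$ of $\mathcal{E}$. The triangle inequality in $L^2(\mathcal{E}')$ gives $\|\bar\varphi-\bar\psi\circ G\|_2\leq\|\varphi-\psi\circ(G\times \mathrm{Id})\|_2$.
\end{proof}

For a linear map $A$ with singular values $s_i(A)$, put
$$\ell^+(A)=\sum_i\max(\log s_i(A),0),\qquad \ell(A)=\Big(\sum_i\log^2s_i(A)\Big)^{1/2}.$$
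Both functions are subadditive under composition, by Horn's majorization of the singular values of a product. Along a stationary integrable product $A_t$, the theorems of Kingman and Oseledets show that $\ell^+(A_t)/t$ converges to the sum of the positive exponents, almost surely and in $L^1$.

The following classical fact will be used to exclude invariant flag measures.

\begin{lemma}\label{shear}
Let $\nil$ be a matrix with $\nil^2=0$. If a probability measure on the complete flags of $\R^n$ is invariant under $I+\nil$, then almost every flag is preserved by $\nil$. If two nilpotent matrices $\nil$ and $\nil'$ preserve the same complete flag, then $\tr(\nil\nil')=0$.
\end{lemma}

\begin{proof}
We have $(I+\nil)^t=I+t\nil$. The Pl\"ucker coordinates of the image of a subspace are polynomials in $t$, so the orbit of every flag converges. Recurrent flags are therefore fixed, and the first claim follows from Poincar\'e recurrence. For the second, both matrices are strictly triangular in a basis adapted to the flag.
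\end{proof}

\section{An Extensive Invariance Principle}

The use of $L^2(\R^n)$ to estimate exponents is due to Furstenberg \cite{F} and Virtser \cite{V}, and the idea of adding entropies along a non-stationary product appears in \cite{GK}. What is new in the next statement is that the right-hand side contains $\ell^+(A)$ in place of $n\log\|A\|$.

\begin{teo}\label{main}
Let $G_1,\dots,G_K$ be independent random cocycles on $\mathcal{E}$, with arbitrary laws, and let $A(x)$ be the linear part of $G_K\circ\cdots\circ G_1$ at $x$. Then
$$\sum_{j=1}^K\kappa(G_j)\leq 4\,\E\int\ell^+(A(x))\,dm(x)+2n\log2 .$$
\end{teo}

\begin{proof}
Denote by $\mathrm{KL}$ the relative entropy and by $\mathcal{I}$ the mutual information. We use the chain rule, the data processing inequality, and the bound
\begin{equation}\label{hellinger}
\int(\sqrt{\rho}-\sqrt{\rho'})^2\leq \mathrm{KL}(\rho\,|\,\rho')
\end{equation}
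for probability densities $\rho$ and $\rho'$.

Let $\omega=(\omega_1,\dots,\omega_K)$ be the independent parameters of the cocycles. Choose $x_0$ with law $m$, independently of $\omega$, and write $A=A(x_0)$. Given $(x_0,\omega)$, let $v_0\in\mathcal{E}_{x_0}$ be a centered Gaussian vector with covariance
$$C=(I+A^TA)^{-1}.$$
Define $Z_0=(x_0,v_0)$ and $Z_j=(x_j,v_j)=G_j(Z_{j-1})$. Each $x_j$ has law $m$ and is independent of $\omega$, because the base maps preserve $m$. Given $(x_K,\omega)$, the vector $v_K$ is Gaussian with covariance
$$C'=ACA^T=I-(I+AA^T)^{-1}.$$
Both $C$ and $C'$ are at most $I$, and $\det C'=\det C$ since $|\det A|=1$.

Put $\Delta=\E\log\det(I+A^TA)$, which we may assume to be finite. The entropy of a centered Gaussian of covariance $C\leq I$, relative to the standard one, is
$$\tfrac12\left(\tr C-n-\log\det C\right)\leq-\tfrac12\log\det C .$$
The mutual information of a pair is at most the entropy of its law relative to any product probability measure. We compare the laws of $(Z_0,\omega)$ and $(Z_K,\omega)$ with the law under which $x$ has distribution $m$, $v$ is a standard Gaussian vector in $\mathcal{E}_x$, and $\omega$ is independent of both. This gives
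$$\mathcal{I}(Z_0;\omega)\leq\Delta/2\qquad\text{and}\qquad \mathcal{I}(Z_K;\omega)\leq\Delta/2 .$$

The $\omega_j$ are independent, and $Z_{j-1}$ is a function of $(Z_0,\omega_1,\dots,\omega_{j-1})$. Hence
$$\mathcal{I}(Z_0;\omega)=\sum_j\mathcal{I}\big((Z_0,\omega_1,\dots,\omega_{j-1});\omega_j\big)\geq\sum_j\mathcal{I}(Z_{j-1};\omega_j).$$
Similarly, $Z_j$ is a function of $(Z_K,\omega_{j+1},\dots,\omega_K)$, and the chain rule in the reverse order gives $\mathcal{I}(Z_K;\omega)\geq\sum_j\mathcal{I}(Z_j;\omega_j)$. Therefore
\begin{equation}\label{info}
\sum_j\big(\mathcal{I}(Z_{j-1};\omega_j)+\mathcal{I}(Z_j;\omega_j)\big)\leq\Delta .
\end{equation}

Let $\varphi_j^2$ be the density of $Z_j$, with $\varphi_j\geq0$. Then $\varphi_j\in\mathcal{D}$, as $x_j$ has law $m$. Let $\rho_j$ be the conditional density of $Z_{j-1}$ given $\omega_j$. Since $G_j$ preserves the measure on $\mathcal{E}$, the conditional density of $Z_j$ given $\omega_j$ is $\rho_j\circ G_j^{-1}$. By \eqref{hellinger},
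$$\E\,\|\sqrt{\rho_j}-\varphi_{j-1}\|_2^2\leq \mathcal{I}(Z_{j-1};\omega_j),\qquad \E\,\|\sqrt{\rho_j}-\varphi_j\circ G_j\|_2^2\leq \mathcal{I}(Z_j;\omega_j).$$
It follows that
$$\kappa(G_j)\leq\E\,\|\varphi_{j-1}-\varphi_j\circ G_j\|_2^2\leq2\,\mathcal{I}(Z_{j-1};\omega_j)+2\,\mathcal{I}(Z_j;\omega_j).$$
By \eqref{info}, the sum over $j$ is at most $2\Delta$. To finish, note that $\log\det(I+A^TA)\leq2\ell^+(A)+n\log2$.
\end{proof}

Next we study the case of small $\kappa$. For $\varphi\in\mathcal{D}$, choose $x$ with law $m$ and then choose $v_1,\dots,v_n\in\mathcal{E}_x$ independently with density $\varphi(x,\cdot)^2$. Almost surely these vectors form a basis, and so they define a complete flag. Its law is a flag measure, which we denote by $\eta_\varphi$.

\begin{lemma}\label{flags}
For every cocycle $G$ and all $\varphi,\psi\in\mathcal{D}$, the total variation norm of $G_*\eta_\varphi-\eta_\psi$ is at most $2n\|\varphi-\psi\circ G\|_2$.
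\end{lemma}

\begin{proof}
We have $\eta_\psi=G_*\eta_{\psi\circ G}$. The $L^1$ distance between the $n$-th tensor powers of two probability densities is at most $n$ times their $L^1$ distance. So the norm is at most $n\int|\varphi^2-(\psi\circ G)^2|$, and the Cauchy--Schwarz inequality gives the claim.
\end{proof}

Suppose now that $\X$ is a manifold, possibly a point, and that $\mathcal{E}$ is a continuous bundle. The flag measures form a weakly compact set, because they have a fixed projection and the fibers are compact. Moreover, $G_*\eta$ is jointly continuous in the continuous cocycle $G$, for uniform convergence on compact sets, and in the flag measure $\eta$.

\begin{prop}\label{rigid}
Let $\omega$ be a random element of a separable metric space. Let $G_k(\omega)$ and $G(\omega)$ be continuous cocycles such that $G_k(\omega)\to G(\omega)$ for each $\omega$, and $G$ depends continuously on $\omega$. If $\kappa(G_k)\to0$, then there are flag measures $\eta$ and $\eta'$ such that $G(\omega)_*\eta=\eta'$ for every $\omega$ in the support of its law.
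\end{prop}

\begin{proof}
Choose $\varphi_k,\psi_k\in\mathcal{D}$ with $\E\|\varphi_k-\psi_k\circ G_k\|_2^2\to0$. Along a subsequence, $\|\varphi_k-\psi_k\circ G_k(\omega)\|_2\to0$ almost surely, $\eta_{\varphi_k}\to\eta$ and $\eta_{\psi_k}\to\eta'$. By Lemma \ref{flags}, $G(\omega)_*\eta=\eta'$ almost surely. This is a closed condition on $\omega$.
\end{proof}

\section{Proof of Theorems A and B}

\begin{proof}[Proof of Theorem A]
Suppose that $\Gamma_k$ preserves no flag measure over $Q_{r_k}$. By Remark \ref{restrict} the same is true for every larger $k$, so we may take $k$ to be a multiple of $D$. Let
$$Q=Q_{r_k}\qquad\text{and}\qquad Q^+=Q_{r_k+2kR}.$$
For large $N$, choose sites $x_1=0,x_2,\dots,x_J$ such that the cubes $x_i+Q^+$ are disjoint and $J\geq c_1|\Lambda|$, with $c_1>0$ independent of $N$. Call a gate \emph{inner} if its site belongs to some $x_i+Q$, and \emph{outer} otherwise.

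\smallskip
\emph{Step 1: factorization.} Write $L_j=L_j^\circ\prod_iL_j^i$, where $L^\circ_j$ collects the outer gates and $L_j^i$ the gates with sites in $x_i+Q$. Let $P_j=L^\circ_{j-1}\cdots L^\circ_1$, with $P_1$ the identity. By Remark \ref{cone}, the map $P_j^{-1}L_j^iP_j$ is supported in $x_i+Q^+$ and involves only gates with sites in that cube. In particular, such maps commute for different $i$. Moving all the outer layers to the left, we obtain
\begin{equation}\label{factor}
L_k\cdots L_1=P_{k+1}\,f_1\cdots f_J,\qquad f_i=(P_k^{-1}L_k^iP_k)\cdots(P_1^{-1}L_1^iP_1).
\end{equation}
Given the outer gates, $P_{k+1}$ is deterministic and the $f_i$ are independent. Let $\kappa_i$ be the value of $\kappa$ for $Df_i$, acting on $TM^{x_i+Q^+}$, under this conditional law. It is a function of the outer gates, and its mean $\bar\kappa$ depends neither on $i$ nor on $N$.

\smallskip
\emph{Step 2: $\bar\kappa>0$.} Suppose that $\kappa_1=0$ for some value of the outer gates. Proposition \ref{rigid}, applied to a constant sequence, gives a flag measure $\eta$ over $Q^+$ whose image under $Df_1(\omega)$ is the same for all choices $\omega$ of inner gates in their supports. So $\eta$ is invariant under the derivative of every map $f_1(\omega)^{-1}f_1(\omega')$.

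The map $P_{k+1}f_1$ is the composition of the first $k$ layers, with the inner gates of the other cubes deleted. Hence, if $\omega$ and $\omega'$ differ in a single gate with site in $Q_k$, then $f_1(\omega)^{-1}f_1(\omega')$ is the corresponding switch. Every element of $\Gamma_k$ arises in this way, since it involves only gates with sites in $Q$. By Remark \ref{restrict}, $\Gamma_k$ preserves a flag measure over $Q$, a contradiction. Thus $\kappa_1>0$ almost surely, and $\bar\kappa>0$.

\smallskip
\emph{Step 3: the sum of the positive exponents.} Factor each of $s$ consecutive groups of $k$ layers as in \eqref{factor}. Condition on all the outer gates and apply Theorem \ref{main} and Lemma \ref{local}. After taking expectations, we get
$$sJ\bar\kappa\leq4\,\E\int\ell^+\big(DF^{sk/D}\big)\,d\mu^\Lambda+2n\log2 .$$
Dividing by $s$ and letting $s\to\infty$ gives $J\bar\kappa\leq4(k/D)\Sigma_N^+$. That is, $\Sigma^+_N\geq c_2|\Lambda|$ with $c_2>0$ independent of $N$.

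\smallskip
\emph{Step 4: counting.} Each layer is a composition of a bounded number of maps, each of which is a product of gates with disjoint supports. The derivative of such a map is block diagonal, so its $\ell^2$ is the sum of the $\ell^2$ of the blocks. For a gate, $\ell(Dg)\leq C\log\|Dg\|$ because $|\det Dg|=1$. Condition (b) in Definition \ref{circuit}, the invariance of $\mu^\Lambda$ and subadditivity now show that $\ell(DF^t)$ has $L^2$ norm at most $C_1t|\Lambda|^{1/2}$, with $C_1$ independent of $N$. By Fatou's lemma, $\int\sum_i\lambda_i^2\,d\mu^\Lambda\leq C_1^2|\Lambda|$. Then, for every $c>0$,
$$c_2|\Lambda|\leq\Sigma_N^+\leq c\,|\Lambda|\dim M+C_1|\Lambda|^{1/2}\Big(\int\#\{i:\lambda_i\geq c\}\,d\mu^\Lambda\Big)^{1/2}.$$
For $c\leq c_2/(2\dim M)$, the last integral is at least $(c_2/2C_1)^2|\Lambda|$. So the circuit is extensively chaotic.
\end{proof}

We fix some notation for the standard maps. Let $H(q)$ be the Hessian of $V$ at $q$, let $e_x$ be the unit vector at the site $x$, and for a square matrix $B$ put
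$$U^+(B)=\begin{pmatrix}I&B\\0&I\end{pmatrix},\qquad U^-(B)=\begin{pmatrix}I&0\\B&I\end{pmatrix}.$$

\begin{obs}\label{hessian}
The symmetric matrix $H(q+be_0)-H(q)$ vanishes outside $Q_{2R}\times Q_{2R}$, and it depends only on $b$ and $q|_{Q_{2R}}$. If $V$ is non-trivial, it is non-zero for some $q$ and $b$. Indeed, by translation invariance some function $b\mapsto V(q+be_0)$ is not constant. As it is periodic, its second derivative is not constant either.
\end{obs}

\begin{proof}[Proof of Theorem B]
The dynamics \eqref{standard} is a conservative random circuit on $M=\T^2$ with three layers: the noise, the kick $(q,p)\mapsto(q,p-\nabla V(q))$, and the shear $S(q,p)=(q+p,p)$. Fix $b_0$ in the support of the noise. Let $K$ be the composition of the first two layers when the noise equals $b_0$ at every site, and let $f=SK$. Denote by $\tau_{x,b}$ the translation by $(0,be_x)$, which commutes with $K$, and by $\tau^\pm_{x,b}$ the translation by $(\pm be_x,be_x)$. Omitting the subscripts,
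\begin{equation}\label{conjugates}
f\tau f^{-1}=\tau^+,\qquad f^{-1}\tau f=K^{-1}\tau^-K,\qquad f^2\tau f^{-2}=SK\tau^+K^{-1}S^{-1}.
\end{equation}
Since the noise is non-arithmetic, the points $b$ such that $b_0+b$ is in its support generate a dense subgroup of $\T$.

An $L^2$ function that is invariant under the Markov operator is invariant under almost every realization of the random map, and so under all the maps in the support. It is then invariant under $f$ and under all the $\tau_{x,b}$ and $\tau^+_{x,b}$, which generate the translations. So it is constant. This proves ergodicity.

It remains to exclude alternative (b) of Theorem A. Suppose that $\Gamma_k$ preserves a flag measure, with $k$ large. If $b_0+b$ is in the support of the noise, the maps
$$f^{-j}\tau_{x,b}f^j,\qquad0\leq j\leq3,\quad x\in Q_{2R},$$
are switches in $\Gamma_k$. For fixed $j$ and $x$, the set of $b$ for which this map preserves the measure is a closed subgroup, so it is all of $\T$. By Remark \ref{cone}, conjugating these maps by $f^2$ amounts to conjugating them by the composition of those gates of $f^2$ whose sites lie in $Q_k$. Push the measure forward by this composition and apply Remark \ref{restrict}. We obtain a flag measure $\eta$ over $Q_{2R}$ that is invariant under $\tau_{x,b}$ and $\tau^+_{x,b}$ for all $x\in Q_{2R}$, and under the last two maps in \eqref{conjugates} for $x=0$.

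Translations have derivative $I$, so $\eta=\Leb\times\eta_0$ for a probability measure $\eta_0$ on flags. Consequently, $\eta_0$ is invariant under the Jacobian matrices of the other two maps at almost every point, and by continuity at every point. Since $DK=U^-(-H)$, these matrices are
$$U^-\big(H(q-be_0)-H(q)\big)\qquad\text{and}\qquad S\,U^-\big(H(q)-H(q+be_0)\big)S^{-1},$$
with $q$ and $b$ arbitrary. By Remark \ref{hessian}, there is a symmetric matrix $B\neq0$ such that $\eta_0$ is invariant under $U^-(B)=I+\nil$ and $SU^-(B)S^{-1}=I+\nil'$, where
$$\nil=\begin{pmatrix}0&0\\B&0\end{pmatrix},\qquad \nil'=\begin{pmatrix}B&-B\\B&-B\end{pmatrix}.$$
But $\tr(\nil\nil')=-\tr B^2\neq0$, which contradicts Lemma \ref{shear}.
\end{proof}

\section{Proof of Theorem C}

The stationary measure of \eqref{damped} is not preserved by the individual maps. For this reason we condition on most of the trajectory and apply Theorem \ref{main} with $\X$ a point. Throughout this section $\gamma\leq1/2$, and the constants depend only on $\Phi$ and $\sigma$.

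Start the process from the stationary measure. Lift $q_0$ to $\R^\Lambda$, set $q_{-1}=q_0-p_0$, and let $q_{t+1}=q_t+p_{t+1}$ in $\R^\Lambda$. Then
\begin{equation}\label{path}
\sigma\xi_t=q_{t+1}-(2-\gamma)q_t+(1-\gamma)q_{t-1}+\nabla V(q_t).
\end{equation}
Let $\beta=\sqrt{1-\gamma}$. Writing a solution of the linearized equation as $\beta^t\zeta_t$, we find $(\zeta_{t+1},\zeta_t)=T_t(\zeta_t,\zeta_{t-1})$, where
$$T_t=U^+(E_t)\,\mathsf{J},\qquad E_t=\beta^{-1}\big((2-\gamma)I-H(q_t)\big),\qquad \mathsf{J}=\begin{pmatrix}0&-I\\I&0\end{pmatrix}.$$
The matrices $T_t$ have determinant one and uniformly bounded norm. If $\tilde\lambda_i$ are their exponents, then $\lambda_i=\tilde\lambda_i+\log\beta$. It is therefore enough to prove that
\begin{equation}\label{goalC}
\sum_i\max(\tilde\lambda_i,0)\geq c_1|\Lambda|.
\end{equation}
Indeed, there are $2|\Lambda|$ exponents and they are uniformly bounded. So \eqref{goalC} implies that a fixed fraction of the $\tilde\lambda_i$ exceed $c_1/4$, and the corresponding $\lambda_i$ exceed $c_1/8$ when $\gamma$ is small.

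\subsection{Independent factors}

Choose $\Lambda_0\subset\Lambda$ with $|\Lambda_0|\geq c_2|\Lambda|$ such that the cubes $x+Q_{2R}$, $x\in\Lambda_0$, are disjoint. Fix $s\geq1$. A \emph{cell} is a pair $(t,x)$ with $t\in\{1,5,\dots,4s-3\}$ and $x\in\Lambda_0$. Its \emph{free variables} are $q_t(x)$ and $q_{t+1}(x)$. All the other coordinates of $q_{-1},\dots,q_{4s}$ are called \emph{frozen}.

Given $(q_{-1},q_0)$, the density of $(q_1,\dots,q_{4s})$ is a product of Gaussian factors, one for each component of \eqref{path} with $0\leq t<4s$. The free variables of $(t,x)$ appear only in the factors with indices in
$$\mathcal{N}(t,x)=\{t-1,t,t+1,t+2\}\times(x+Q_{2R}).$$
These sets are disjoint. So, given the frozen variables, the free variables of different cells are independent.

For $x\in\Lambda_0$, let $B_x(q,b)$ be the change in $H(q)$ when the coordinate $q(x)$ is moved from $0$ to $b$. It depends only on $b$ and on the coordinates of $q$ in $(x+Q_{2R})\setminus\{x\}$, modulo one. No translate of $\Phi$ involves two points of $\Lambda_0$. Hence, for the times that carry free variables,
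$$E_t=E_t^\circ-\beta^{-1}\sum_{x\in\Lambda_0}B_x\big(q_t,q_t(x)\big),$$
where $E^\circ_t$ is a function of the frozen variables. Since $\mathsf{J}U^+(B)\mathsf{J}^{-1}=U^-(-B)$, for $t\in\{1,5,\dots,4s-3\}$ we have
$$T_{t+1}T_t=U^+(E^\circ_{t+1})\Big(\prod_{x\in\Lambda_0}G_{t,x}\Big)\mathsf{J}\,U^+(E_t^\circ)\,\mathsf{J},$$
with
$$G_{t,x}=U^+\big(-\beta^{-1}B_x(q_{t+1},q_{t+1}(x))\big)\;U^-\big(\beta^{-1}B_x(q_t,q_t(x))\big).$$
The matrix $G_{t,x}$ acts only on the coordinates in $x+Q_{2R}$. Given the frozen variables, these matrices are independent and all the other factors of $T_{4s}\cdots T_1$ are deterministic. Let $\kappa_{t,x}$ be the value of $\kappa$ for the conditional law of $G_{t,x}$, restricted to those coordinates.

\subsection{A lower bound for each cell}

We translate $x$ to the origin and drop it from the notation $B_x$. By Remark \ref{hessian} there are $q^*$ and $b^*$ with $B(q^*,b^*)\neq0$. Choose a compact neighborhood $O\subset\T^{Q_{2R}}$ of $q^*$ such that
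\begin{equation}\label{trace}
\tr\big(B(q',b^*)B(q,b^*)\big)>0\qquad\text{for all }q,q'\in O .
\end{equation}
For $q,q'\in O$ and $\gamma\in[0,1/2]$, consider the random matrix
$$\widehat G(b,b')=U^+\big(-\beta^{-1}B(q',b')\big)\;U^-\big(\beta^{-1}B(q,b)\big),$$
with $(b,b')$ uniform on $\T^2$. We claim that $\kappa(\widehat G)\geq\kappa_0$ for some $\kappa_0>0$ independent of $(q,q',\gamma)$. Otherwise, by compactness and Proposition \ref{rigid}, for some value of these parameters there are flag measures with $\widehat G(b,b')_*\eta=\eta'$ for all $(b,b')$. As $\widehat G(0,0)=I$, we have $\eta=\eta'$. So $\eta$ is invariant under the shears $\widehat G(b^*,0)$ and $\widehat G(0,b^*)$. Together with \eqref{trace}, this contradicts Lemma \ref{shear}, and the claim follows.

Let $\mathcal{A}$ be the event that $|\sigma\xi|\leq1$ on $\mathcal{N}(t,x)$ and that the restrictions of $q_t$ and $q_{t+1}$ to $x+Q_{2R}$ lie in $O$ modulo one. Its probability is at least some $p_0>0$. This is because, given the past, each coordinate of the next configuration is a known number plus an independent copy of $\sigma\xi$, whose density is bounded below on $[0,1]$.

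The conditional density of the free variables of the cell is the product of the Gaussian factors with indices in $\mathcal{N}(t,x)$, divided by its integral. This integral is bounded above by a constant. To see it, bound every factor by its maximum, except those with indices $(t-1,x)$ and $(t,x)$, and integrate these two first in $q_{t+1}(x)$ and then in $q_t(x)$.

On the other hand, shifting the free variables by a vector of $[0,1]^2$ changes each component of \eqref{path} by a bounded amount. So, when $\mathcal{A}$ occurs, the conditional density is at least some $\theta>0$ on a unit square. The conditional law of the free variables modulo one is then at least $\theta\Leb$, and the definition of $\kappa$ gives $\kappa_{t,x}\geq\theta\kappa_0$. We conclude that $\E\,\kappa_{t,x}\geq p_0\theta\kappa_0$.

Finally, apply Theorem \ref{main} and Lemma \ref{local} conditionally on the frozen variables and take expectations:
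$$s\,|\Lambda_0|\,p_0\theta\kappa_0\leq4\,\E\,\ell^+(T_{4s}\cdots T_1)+4|\Lambda|\log2 .$$
Dividing by $s$ and letting $s\to\infty$ proves \eqref{goalC}, and with it Theorem C.\qed

\section{Proof of Theorem D}

Start \eqref{lorenz} from the standard Gaussian measure. The derivative of the solution with respect to the initial condition is $e^{-\epsilon t}A_t$, where $A_0=I$ and
$$dA=\sum_kDX_k(u)A\,dt+\sigma\sum_kDX_k(u)A\circ dW_k' .$$
We have $\det A_t=1$. If $\tilde\lambda_1\geq\cdots\geq\tilde\lambda_N$ are the exponents of $A_t$, then $\lambda_i=\tilde\lambda_i-\epsilon$. We denote by $\phi^k_t$ the flow of $X_k$.

\subsection{Two adjacent vector fields}

The fields $X_1$ and $X_2$ involve only the coordinates $(u_0,u_1,u_2,u_3)$. Let $\X=\R^4$, with the standard Gaussian measure, and $\mathcal{E}=T\R^4$. As in \cite{BBP}, shearing is what excludes an invariant structure.

\begin{lemma}\label{twist}
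No flag measure is invariant under both flows $D\phi^1_t$ and $D\phi^2_t$.
\end{lemma}

\begin{proof}
Suppose that $\eta$ is such a measure. Write $X_2=u_1Y$, with $Y=u_3\partial_2-u_2\partial_3$. Use polar coordinates in the plane $(u_2,u_3)$, which are defined almost everywhere. In the corresponding frame, $D\phi_t^2$ is the constant matrix $I+t\nil$, where $\nil=Y\otimes du_1$. By Lemma \ref{shear}, $\eta$-almost every flag is preserved by $\nil$.

Let $g=\phi^1_1$. Since $\eta$ is invariant under $Dg$, almost every flag is also preserved by the pullback $\nil'=g^*Y\otimes d(u_1\circ g)$. The map $g$ rotates $(u_1,u_2)$ and fixes $u_0$ and $u_3$, with
$$u_1\circ g^{\pm1}=u_1\cos u_0\pm u_2\sin u_0 .$$
Thus $d(u_1\circ g)(Y)=u_3\sin u_0$ and $du_1(g^*Y)=-u_3\sin u_0$. It follows that $\tr(\nil\nil')=-u_3^2\sin^2u_0$, which is non-zero almost everywhere. This contradicts Lemma \ref{shear}.
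\end{proof}

\begin{lemma}\label{quadratic}
Let $G_s$ be uniformly distributed among the four cocycles $D\phi^k_{\pm s}$, $k\in\{1,2\}$. There is $\kappa_1>0$ such that $\kappa(G_s)\geq\kappa_1s^2$ for every small $s>0$.
\end{lemma}

\begin{proof}
Otherwise, along a sequence $s\to0$, there are $\varphi_s,\psi_s\in\mathcal{D}$ such that $\|\varphi_s-\psi_s\circ D\phi^k_{\pm s}\|_2=o(s)$ for both signs and both values of $k$. Composition with a cocycle is an isometry, so $\|\psi_s-\psi_s\circ D\phi^k_{2s}\|_2=o(s)$. Fix $t>0$ and let $t_s=2s\lfloor t/2s\rfloor$. By the triangle inequality, $\|\psi_s-\psi_s\circ D\phi^k_{t_s}\|_2\to0$. By Lemma \ref{flags}, any accumulation point of $\eta_{\psi_s}$ is invariant under $D\phi^k_t$, for every $t$ and both values of $k$. This contradicts Lemma \ref{twist}.
\end{proof}

\subsection{The sum of the positive exponents}

Fix $N\geq4$ and an integer $t\geq1$. For $h>0$ with $1/h\in\Z$, define a Markov chain $(u^h,A^h)$ with the same initial law as $(u,A)$. One step consists of the following operations, with all random choices independent:
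\begin{enumerate}[label=(\alph*)]
\item apply the time-$h$ flow of $\sum_kX_k$;
\item replace $u$ by $e^{-\epsilon h}u+(1-e^{-2\epsilon h})^{1/2}\zeta$, where $\zeta$ is a standard Gaussian vector;
\item for $i=1,\dots,\lfloor N/2\rfloor$ in turn, choose $k\in\{2i-1,2i\}$ and a sign uniformly, and apply $\phi^k_{\pm\sigma\sqrt{2h}}$;
\item if $N$ is odd, apply $\phi^N_{\pm\sigma\sqrt h}$ with a uniform sign.
\end{enumerate}
In (a), (c) and (d), the matrix is multiplied by the derivative of the map that was applied. In (b) it is unchanged. Let $A^h_t$ be the matrix after $t/h$ steps.

To apply Theorem \ref{main}, take for $\X$ the space of $u$ together with the $t/h$ vectors $\zeta$, with the standard Gaussian measure, and let $\mathcal{E}=\X\times\R^N$. Operation (b) extends to a rotation of the pair $(u,\zeta)$, so it is a deterministic cocycle. All the operations are then independent random cocycles, and each one in (c) is the product of $G_{\sigma\sqrt{2h}}$ and an identity. Lemmas \ref{local} and \ref{quadratic} give, for small $h$,
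\begin{equation}\label{scheme}
2\kappa_1\sigma^2\lfloor N/2\rfloor\,t\leq4\,\E\,\ell^+(A^h_t)+2N\log2 .
\end{equation}

We now let $h\to0$. By Taylor's formula, the mean and the covariance of one step, divided by $h$, converge locally uniformly to the It\^o drift and the diffusion matrix of $(u,A)$. The fourth moment of one step is locally $O(h^2)$. The limit equation has smooth coefficients and does not explode. By the diffusion approximation theorem for Markov chains \cite[Section 11.2]{SV}, $A^h_t$ converges in law to $A_t$.

The variables $\ell^+(A_t^h)$ are uniformly integrable. Indeed, let $\Psi$ be the logarithm of the Hilbert--Schmidt norm of the matrix, so that $\ell^+\leq N\Psi$. Along each flow in (a), (c) and (d), $|u|$ is constant and the first two derivatives of $\Psi$ are $O(1+|u|^2)$. Moreover, $u$ is a standard Gaussian vector before every operation. So each operation changes $\Psi$ by a martingale increment of size $O(\sqrt h)$ in $L^2$, plus a remainder of size $O(h)$ in $L^2$. Hence $\Psi(A_t^h)$ is bounded in $L^2$ as $h\to0$.

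Therefore \eqref{scheme} holds with $A_t$ in place of $A^h_t$. Let $t\to\infty$ and use $\lfloor N/2\rfloor\geq N/3$. With $a=\kappa_1/24$, we obtain
\begin{equation}\label{sumD}
\sum_i\max(\tilde\lambda_i,0)\geq4a\sigma^2N .
\end{equation}
For $\epsilon\leq a\sigma^2$ this gives $\sum_i\max(\lambda_i,0)\geq3a\sigma^2N$, which proves the last assertion of Theorem D.

\subsection{The number of positive exponents}

We claim that, for an absolute constant $C$ and every $r\leq N$,
\begin{equation}\label{upper}
\tilde\lambda_1+\cdots+\tilde\lambda_r\leq C(1+\sigma^2)\sqrt{rN}.
\end{equation}
Take a uniformly distributed $r$-plane, independent of the process. Let $P$ be the orthogonal projection onto its image under $A_t$, and let $\Theta_t$ be the logarithm of the factor by which $A_t$ expands volume on the plane. Almost surely, $\Theta_t/t$ converges to the left-hand side of \eqref{upper}. With $M_k=DX_k(u)$,
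$$d\Theta=\sum_k\tr(PM_k)\,dt+\sigma\sum_k\tr(PM_k)\circ dW'_k .$$
The derivative of $P$ along the lift of $X_k$ is $P_k'=(I-P)M_kP+PM_k^T(I-P)$. So the It\^o drift of $\Theta$ is
$$\sum_k\tr(PM_k)+\frac{\sigma^2}{2}\sum_k\Big(\tr(P_k'M_k)+\tr(P\,\partial_{X_k}M_k)\Big).$$

The matrices $M_k$ and $\partial_{X_k}M_k$ vanish outside the block with indices $k-1,k,k+1$. Their entries are, respectively, linear and quadratic in those three coordinates. Consequently, the terms with index $k$ are bounded by an absolute constant times
$$(1+\sigma^2)\Big(1+\sum_{|j-k|\leq1}u_j^2\Big)\sum_{|j-k|\leq1}P_{jj}.$$
Since $0\leq P_{jj}\leq1$ and $\sum_jP_{jj}=r$, the Cauchy--Schwarz inequality bounds the drift by an absolute constant times $(1+\sigma^2)\sqrt r\,\big(\sum_j(1+u_j^4)\big)^{1/2}$. The martingale part of $\Theta_t$ has quadratic variation $O(t)$, so it is $o(t)$ almost surely. The ergodic theorem and Jensen's inequality now give \eqref{upper}.

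Let $r$ be the number of indices with $\tilde\lambda_i>2a\sigma^2$. By \eqref{sumD} and \eqref{upper},
$$4a\sigma^2N\leq2a\sigma^2N+C(1+\sigma^2)\sqrt{rN}.$$
Hence $r\geq cN$, with $c=\big(2a\sigma^2/(C(1+\sigma^2))\big)^2$. If $\epsilon\leq a\sigma^2$, then $\lambda_i=\tilde\lambda_i-\epsilon>a\sigma^2$ for each of these indices. This completes the proof of Theorem D.\qed

\end{document}
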